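\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}

\def\finedim#1{{\hfill\hbox{\enspace\fbox{\ref{#1}}}}\vspace{5pt}}
\def\dimo#1{\noindent{\it Proof of}\hspace{4pt}\ref{#1}.}
\def\mr{\mathbb{R}}
\def\mz{\mathbb{Z}}
\def\mh{\mathbb{H}}
\def\VV{\mathcal{V}}
\def\CC{\mathcal{C}}
\def\TT{\mathcal{T}}
\def\vol{\mathrm{vol}}
\def\mass{\mathrm{mass}}
\def\CAT{\mathrm{CAT}}
\def\la{\langle}
\def\ra{\rangle}

\title{Epstein--Penner Decompositions and a Negatively Curved 6-Theorem
in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\small{\sc Abstract}. We show that the negative curvature provided by
the Gromov--Thurston $2\pi$ theorem persists down to the constant $6$, in every
dimension. If a cusped hyperbolic $n$-manifold is Dehn filled along slopes
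longer than $6$, then the universal cover of the result, with the cores
collapsed to points, carries an invariant $\CAT(-1)$ metric. For slopes of
length $6$ the metric is $\CAT(0)$. It is obtained by giving explicit compact
shapes to the cells of the Epstein--Penner decomposition. The constant $6$ is
optimal in every dimension. We deduce that these fillings are aspherical, and
we bound their simplicial volume from below. In dimension $3$ this gives a
volume estimate and a finiteness theorem throughout the range of the $6$-theorem
of Agol and Lackenby.}

\vspace{.7cm}

\noindent Thurston's hyperbolic Dehn filling theorem~\cite{thurston,pepo} does
not say how long a slope must be for the filled manifold to be negatively
curved. Two classical results give an answer in terms of the length of the slope
on a horospherical section of the cusp. The $2\pi$ theorem of Gromov and
Thurston~\cite{blho} produces a metric, so it controls volume and extends to all
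dimensions. The $6$-theorem of Agol~\cite{agol} and Lackenby~\cite{lack} has the
optimal constant, but it is proved by estimating the area of surfaces and it
produces no metric. The purpose of this paper is to prove a single theorem with
both features.

Let $M=\mh^n/\Gamma$, with $n\geq3$, be a complete non-compact hyperbolic
manifold of finite volume. Fix horospherical neighbourhoods of its cusps, whose
lifts are horoballs with disjoint interiors. The peripheral subgroups
$P_1,\dots,P_k$ act by Euclidean isometries on the corresponding horospheres. A
{\em filling} is a choice of normal subgroups $N_i\lhd P_i$. It has {\em length
at least $\ell$} if every non-trivial element of every $N_i$ moves all points of
the horosphere by at least $\ell$. Let $K$ be the normal closure of the $N_i$'s
in $\Gamma$, and set $G=\Gamma/K$. The Epstein--Penner decomposition~\cite{eppe}
turns the union $\Sigma$ of $\mh^n$ and the parabolic fixed points into a
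polyhedral complex, and $G$ acts on
$$X=\Sigma/K.$$
For an edge $e$, let $\delta(e)\geq0$ be the distance between the horoballs at
its ends.

\begin{teo}\label{main:teo}
Consider a filling of length at least $\ell$, where $\ell\geq6$. Then
$K\cap P_i=N_i$ for all $i$. Moreover:
\begin{enumerate}
\item\label{flat:point} The cells of $X$ can be given the shapes of Euclidean
polytopes, with $e$ of length ${\rm e}^{\delta(e)/2}$, so that $X$ is $\CAT(0)$
and $G$ acts by isometries.
\item\label{hyp:point} If $\ell>6$, the cells can be given the shapes of compact
hyperbolic polytopes, with $e$ of length $d(e)$ determined by
$$\sinh\frac{d(e)}2=\frac\kappa2\,{\rm e}^{\delta(e)/2},\qquad
\kappa=\sqrt{\cot^2(\pi/\ell)-3},$$
so that $X$ is $\CAT(-1)$ and $G$ acts by isometries. For this metric
$$\vol(X/G)\geq\frac{n-1}{2n}
\Big(2\cos\frac{2\pi}\ell-1\Big)^{\frac{n+1}2}\vol(M).$$
\item\label{sharp:point} The inequality $\ell>6$ cannot be weakened in any
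dimension: for every $n\geq3$ there are an $M$ and a filling of length at least
$6$, with all $P_i/N_i$ finite, such that $G$ is not word hyperbolic.
\end{enumerate}
\end{teo}

Suppose now that $M$ is orientable and its cusp sections are tori. A {\em slope}
is a primitive element of $P_i\cong\mz^{n-1}$, up to sign. Dehn filling along it
consists in attaching $D^2\times T^{n-2}$ to the truncated cusp, with
$\partial D^2$ glued to the slope. The torus $\{0\}\times T^{n-2}$ is the {\em
core}.

\begin{teo}\label{filling:teo}
Let $W$ be obtained from $M$ by filling all the cusps along slopes of length at
least $\ell$, where $\ell\geq6$. Then:
\begin{enumerate}
\item\label{asph:point} $W$ is aspherical and the cores are $\pi_1$-injective.
\item\label{rel:point} If $\ell>6$, then $\pi_1(W)$ is hyperbolic relative to
the fundamental groups of the cores.
\item\label{norm:point} If $\ell>6$, the simplicial volume of $W$ satisfies
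$$\|W\|\geq\frac{(n-1)!}{\pi}\cdot\frac{n-1}{2n}
\Big(2\cos\frac{2\pi}\ell-1\Big)^{\frac{n+1}2}\vol(M).$$
\end{enumerate}
\end{teo}

For $n=3$ the first two points recover the $6$-theorem. Hence, by
geometrization, $W$ is hyperbolic when $\ell>6$. The third point then gives:

\begin{cor}\label{three:cor}
Let $n=3$ and $\ell>6$.
\begin{enumerate}
\item We have
$\vol(W)\geq\frac15\big(2\cos(2\pi/\ell)-1\big)^2\,\vol(M)$.
\item A given closed $3$-manifold arises in only finitely many ways by filling a
cusped hyperbolic manifold along slopes of length at least $\ell$.
\end{enumerate}
\end{cor}

Let us compare these statements with earlier work. Above $2\pi$ they are
essentially known, by constructions which modify the hyperbolic metric inside
the cusps. Non-positively curved Dehn fillings in higher dimension go back to
Schroeder~\cite{schr}. The $\CAT(0)$ and $\CAT(-1)$ fillings by more general
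subgroups are due to Mosher and Sageev~\cite{mosa} and to Fujiwara and
Manning~\cite{fuma}, who also studied simplicial volume~\cite{fuma2}. In
dimension $3$, the volume estimate and the finiteness statement were proved for
$\ell>2\pi$ by Cooper and Lackenby~\cite{cola}. Futer, Kalfagianni and
Purcell~\cite{fkp} obtained the explicit factor $(1-(2\pi/\ell)^2)^{3/2}$, which
is better than ours for long slopes and vanishes at $2\pi$. For
$6\leq\ell\leq2\pi$ the metrics, the asphericity in dimension at least $4$, and
the volume estimates (already in dimension $3$) are new, as far as we know.
Point~\ref{sharp:point} of Theorem~\ref{main:teo} is modelled on Agol's
$3$-dimensional example~\cite{agol}. We stress that our metric lives on $X$: we
do not construct a Riemannian metric of non-positive curvature on $W$.

The proof starts from the same object as the proof of Thurston's theorem by
Petronio and Porti~\cite{pepo}, namely the Epstein--Penner decomposition. They
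subdivide its cells and deform them as ideal tetrahedra, some of which are flat
and become negatively oriented. Ge~\cite{ge} has since shown that flat
tetrahedra can be avoided in the complete structure, while Futer, Purcell and
Schleimer~\cite{fps} have found hyperbolic fillings with no positively oriented
triangulation spun about the core. We do not subdivide, and we make the vertices
finite instead of spinning them, so no cell ever degenerates.

The Euclidean shapes in Theorem~\ref{main:teo} are those of Epstein and Penner.
Their relation to non-positive curvature, through polar duals of hyperbolic
polytopes, was found by Charney, Davis and Moussong~\cite{cdm}. The hyperbolic
shapes come from viewing the same convex hull in anti-de Sitter space; for
surfaces the resulting formula for $d(e)$ is familiar from discrete conformal
geometry~\cite{bps}. These ingredients give the right curvature on $\Sigma$, and
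the problem is to retain it on $X$. The new step, in
Section~\ref{link:section}, is a sharp lower bound on the length of periodic
geodesics in the link of a vertex. It plays in all dimensions the role that
B\"or\"oczky's bound $3/\pi$ for horodisc packings~\cite{boro} plays in the
$6$-theorem.

\section{Compact shapes for the ideal cells}\label{shapes:section}

In this section we define a one-parameter family of metrics on $\Sigma$, and we
describe the links of the vertices in coordinates. We refer to~\cite{brha} for
polyhedral complexes, links and curvature bounds.

\paragraph{The convex hull.} We realize $\mh^n$ as the future unit hyperboloid
in Minkowski space $E$, whose form $\la\,,\ra$ has signature $(n,1)$. A future
null vector $v$ determines the horoball
$B_v=\{p\in\mh^n:-2\la p,v\ra\leq1\}$, and $\log(-2\la p,v\ra)$ is the signed
distance from $p$ to $\partial B_v$. Let $\VV$ be the set of vectors
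corresponding to our horoballs. If $v,w\in\VV$ are distinct and their horoballs
are at distance $\delta$, we set $\lambda(v,w)={\rm e}^{\delta/2}$. Then
\begin{equation}\label{lambda:eq}
\la v-w,v-w\ra=-2\la v,w\ra=\lambda(v,w)^2\geq1.
\end{equation}

Let $\CC$ be the closed convex hull of $\VV$. We use the following facts
from~\cite{eppe}. The part of $\partial\CC$ inside the light cone, together with
$\VV$, is a union of compact convex $n$-dimensional polytopes, called {\em
facets}, with vertices in $\VV$. There are finitely many of them modulo
$\Gamma$. Each facet $F$ is the intersection of $\CC$ with a support hyperplane
$\la x,y_F\ra=-b_F$, where $y_F\in\mh^n$ and $b_F>0$. The radial projections of
the facets form a locally finite decomposition of $\mh^n$ into ideal polytopes.
We identify $\Sigma$ with the union of the facets, so its set of vertices is
$\VV$. Since $\Gamma$ is torsion-free, the vertices are the only cells with
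non-trivial stabilizer.

\paragraph{A family of metrics.} For $\kappa\geq0$ and $\la x,x\ra\leq0$ we
define a quadratic form on $E$ by
$$g_x(\xi)=\frac{\la\xi,\xi\ra}{1-\kappa^2\la x,x\ra}+
\frac{\kappa^2\la x,\xi\ra^2}{(1-\kappa^2\la x,x\ra)^2}.$$
We use the same symbol for the associated bilinear form.

\begin{lem}\label{shape:lem}
The restriction of $g$ makes every facet a compact convex polytope of constant
curvature $-\kappa^2$. An edge $[v,w]$ has length $\lambda(v,w)$ if $\kappa=0$.
If $\kappa>0$, its length $d$ for the metric $\kappa^2g$ satisfies
$\sinh(d/2)=\kappa\lambda(v,w)/2$.
\end{lem}

\dimo{shape:lem} Write the points of $F$ as $x=b_Fy_F+\eta$, with $\eta$ in the
Euclidean space $y_F^\perp$. The vertices lie on the sphere $|\eta|=b_F$. For
$\kappa=0$ we have $g=|d\eta|^2$, and we conclude by~(\ref{lambda:eq}). For
$\kappa>0$, set $R^2=b_F^2+\kappa^{-2}$. Then
\begin{equation}\label{klein:eq}
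\kappa^2g=\frac{|d\eta|^2}{R^2-|\eta|^2}+
\frac{(\eta\cdot d\eta)^2}{(R^2-|\eta|^2)^2},
\end{equation}
which is the Klein model of $\mh^n$ on the ball of radius $R>b_F$. For two
vertices $\eta,\eta'$ we get
$\cosh d=(R^2-\eta\cdot\eta')/(R^2-b_F^2)=1+\kappa^2|\eta-\eta'|^2/2$.
\finedim{shape:lem}

Since $g$ is defined on the ambient space and is $\Gamma$-invariant, $\Sigma$
becomes a polyhedral complex with finitely many shapes, on which $\Gamma$ acts
by isometries.

\paragraph{The link of a vertex.} Until the end of Section~\ref{link:section} we
fix $\kappa\geq0$ and $v\in\VV$. We denote by $P$ the stabilizer of $v$, and by
$L$ the link of $v$, which is a locally finite piecewise spherical complex. The
form
$$g_v(\xi)=\la\xi,\xi\ra+\kappa^2\la v,\xi\ra^2$$
has signature $(n,1)$, being the pull-back of $\la\,,\ra$ under
$\xi\mapsto\xi+\frac12\kappa^2\la v,\xi\ra v$. Note that
$g_v(\xi,v)=\la\xi,v\ra$, so $v$ is null for $g_v$.

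Choose a null vector $\nu_0$ with $-2\la v,\nu_0\ra=1$, and identify
$\{v,\nu_0\}^\perp$ with $\mr^{n-1}$. For $z\in\mr^{n-1}$ set
$\nu(z)=\nu_0+z+|z|^2v$. This is a null vector, and
$-2\la\nu(z),\nu(z')\ra=|z-z'|^2$. The map $z\mapsto\nu(z)+v$ is an isometry
onto $\partial B_v$, so $P$ acts on $\mr^{n-1}$ as in the introduction. Every
vector $\xi$ with $-2\la\xi,v\ra=1$ can be written uniquely as
$$\xi(z,s)=\nu(z)-(s-\kappa^2/4)\,v,\qquad{\rm and\ then}\quad g_v(\xi(z,s))=s.$$

Let $F$ be a facet containing $v$. Its normal has the form
$y_F=2b_F\big(\nu(c_F)+v/(4b_F^2)\big)$ for some $c_F\in\mr^{n-1}$. The
functional $\varphi_F=-\la\,\cdot\,,y_F\ra$ is non-negative on the directions
from $v$ into $\CC$, and
$$\varphi_F(v)=b_F>0,\qquad
\varphi_F(\xi(z,s))=b_F\big(|z-c_F|^2+h_F^2-s\big),$$
where $h_F^2=1/(4b_F^2)+\kappa^2/4$. The $z$-coordinates of the directions from
$v$ into $F$ fill a convex polytope $F_v\subset\mr^{n-1}$, which is the section
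of the corresponding ideal polytope by a small horosphere. So the $F_v$'s form a
locally finite $P$-invariant tiling of $\mr^{n-1}$. Define $r>0$ by
\begin{equation}\label{r:eq}
r(z)^2=\min_{F\ni v}\big(|z-c_F|^2+h_F^2\big).
\end{equation}
The minimum is attained by $F$ exactly when $z\in F_v$. The link $L$ consists of
the $g_v$-unit vectors $u=\xi(z,r(z)^2)/r(z)$. Since $g_v(d\xi)=|dz|^2$, we have
on each cell of $L$
\begin{equation}\label{linkmetric:eq}
g_v(du)=\frac{|dz|^2-dr^2}{r^2},\qquad\qquad\frac1r=-2\la u,v\ra.
\end{equation}

The vertices of the tiling correspond to the edges $[v,w]$ of $\Sigma$. If $a$
is such a vertex and $\lambda_a=\lambda(v,w)$, then $w=\lambda_a^2\nu(a)$. Hence
$(w-v)/\lambda_a^2=\xi(a,\lambda_a^{-2}+\kappa^2/4)$. Applying~(\ref{lambda:eq})
we obtain, for distinct vertices $a$ and $a'$,
\begin{equation}\label{packing:eq}
r(a)^2=\lambda_a^{-2}+\kappa^2/4,\qquad\lambda_a\geq1,\qquad
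|a-a'|\geq\frac1{\lambda_a\lambda_{a'}}.
\end{equation}

\paragraph{Polar duals.} The next result is due to Rivin and
Hodgson~\cite{riho} for $n=3$, and to Charney and Davis~\cite{chda} in general.
The space it describes is the {\em polar dual} of the convex hull of the
$y_j$'s.

\begin{teo}\label{polar:teo}
Let $y_1,\dots,y_m\in\mh^n$ span $E$. Then the set of unit vectors on the
boundary of the cone $\{\xi:\la\xi,y_j\ra\leq0\ \forall j\}$, with its piecewise
spherical length metric, is $\CAT(1)$.
\end{teo}

\begin{lem}\label{local:lem}
$L$ is locally $\CAT(1)$, and every closed local geodesic in $L$ has length at
least $2\pi$.
\end{lem}

\dimo{local:lem} Let $A\subset L$ be compact. Choose finitely many facets at
$v$, including all those whose cells in $L$ meet $A$. We can arrange that their
functionals $\varphi_F$ span the dual of $E$, because the $c_F$'s form a
$P$-invariant set, which is unbounded and lies in no hyperplane. Each half-space
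$\varphi_F\geq0$ has $g_v$-spacelike boundary and contains $v$ in its interior.
So Theorem~\ref{polar:teo} applies, in $(E,g_v)$, to the intersection of these
half-spaces. By~(\ref{r:eq}), the resulting $\CAT(1)$ space coincides with $L$
near $A$. Taking for $A$ a point or a closed local geodesic, we get the two
assertions. \finedim{local:lem}

\section{Periodic geodesics in the link}\label{link:section}

Define $\alpha\in(0,\pi/3]$ by
$$\cot(\alpha/2)=\sqrt{3+\kappa^2}.$$
This is the angle of the triangle of $\Sigma$ spanned by three mutually tangent
horoballs, when there is one. The whole section is devoted to the following
estimate.

\begin{prop}\label{length:prop}
Let $u:\mr\to L$ be a unit speed local geodesic. Suppose that
$u(t+\Lambda)=\gamma u(t)$ for all $t$, where $\gamma\in P$ and $\Lambda>0$.
Then
$$\Lambda\geq\alpha\cdot\min_{z\in\mr^{n-1}}|\gamma z-z|.$$
\end{prop}

The metric~(\ref{linkmetric:eq}) is induced by a Lorentzian one, and an
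arbitrary path of $L$ can be much shorter than its projection to $\mr^{n-1}$. We
will first use the geodesic condition to compare $\Lambda$ with a length for a
conformal metric on $\mr^{n-1}$. We will then estimate that metric by means of
the packing inequalities~(\ref{packing:eq}).

\paragraph{Corners.} A local geodesic of $L$ is a locally finite concatenation
of great circle arcs, each contained in a cell. We first show that, as a curve
in $E$, it always turns towards the future.

\begin{lem}\label{corner:lem}
Let $\beta_+=u'(t^+)$ and $\beta_-=-u'(t^-)$ be the two unit tangent vectors at
a point of a local geodesic. Then $\la\beta_++\beta_-,v\ra\leq0$.
\end{lem}

\dimo{corner:lem} Let $\TT$ be the intersection of the finitely many half-spaces
$\varphi_F\geq0$ with $\varphi_F(u(t))=0$. Its boundary $\partial\TT$, with the
piecewise Euclidean metric induced by $g_v$, is the product of a line and the
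cone over the link of $u(t)$ in $L$. The vectors $\beta_\pm$ lie in the second
factor and make an angle at least $\pi$. So their distance in $\partial\TT$ is
$2$.

Set $\zeta=\beta_+-\beta_-$. Since all the $\varphi_F(v)$ are positive, there is
a unique function $\theta$ on $[0,1]$ such that
$$x(s)=\beta_-+s\zeta-\theta(s)v\ \in\ \partial\TT.$$
It is piecewise linear and vanishes at $0$ and $1$. As $v$ is null, we have
$g_v(x')=g_v(\zeta)-2\theta'\la\zeta,v\ra$. By the Cauchy--Schwarz inequality,
$$4\leq\Big(\int_0^1\!\sqrt{g_v(x')}\,ds\Big)^2\leq\int_0^1g_v(x')\,ds
=g_v(\zeta)=4-g_v(\beta_++\beta_-).$$
Thus $\beta_++\beta_-$ is causal or zero for $g_v$. It belongs to $\TT$, hence
to a half-space with spacelike boundary containing $v$. So it lies in the same
closed causal cone as $v$, which gives
$g_v(\beta_++\beta_-,v)\leq0$. \finedim{corner:lem}

\paragraph{Unfolding.} For $p\in\mr^{n-1}$ define
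$$H(p)^2=\max_a\big(r(a)^2-|p-a|^2\big),$$
where $a$ runs over the vertices of the tiling. For $\kappa=0$, the graph of $H$
in the upper half-space model is the floor of the Ford domain of $v$. By
(\ref{r:eq}), the function $z\mapsto r(z)^2-|z-p|^2$ is affine on each tile, so
its maximum is attained at a vertex. Therefore
\begin{equation}\label{floor:eq}
r(z)^2-|z-p|^2\leq H(p)^2\qquad{\rm for\ all\ }z,p\in\mr^{n-1}.
\end{equation}
In particular we can take $H$ to be a positive continuous function.

\begin{lem}\label{unfold:lem}
In the situation of Proposition~\ref{length:prop}, there is a polygonal path in
$\mr^{n-1}$, from some point $p$ to $\gamma p$, along which
$\int|dz|/H\leq\Lambda$.
\end{lem}

\dimo{unfold:lem} Cut $u$ periodically into arcs contained in cells, indexed by
$j\in\mz$, with $m$ arcs in each period. Each arc projects to a straight segment
in $\mr^{n-1}$. We parametrize the projection of $u$ by Euclidean arc length, as
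$z(\sigma)$ with $\sigma\in\mr$. Then $z(\sigma+S)=\gamma z(\sigma)$ for some
$S>0$. By~(\ref{r:eq}), on the $j$-th arc we have
$$r^2=(\sigma-c_j)^2+h_j^2$$
for suitable constants $c_j\in\mr$ and $h_j>0$, and $c_{j+m}=c_j+S$. On this arc
define $\psi\in(-\pi/2,\pi/2)$ by
$$\sigma-c_j=r\sin\psi,\qquad h_j=r\cos\psi.$$
Formula~(\ref{linkmetric:eq}) gives $dt=h_j\,d\sigma/r^2=d\psi$. So $\psi$
increases at unit speed along each arc. Moreover
$$\frac d{dt}\big(-2\la u,v\ra\big)=\frac d{dt}\,\frac{\cos\psi}{h_j}
=-\frac{\tan\psi}r.$$

Let $\sigma_j$ be the parameter at which the $j$-th arc ends, and let $r_j$ be
the value of $r$ there. By Lemma~\ref{corner:lem}, the derivative just computed
does not jump down at $\sigma_j$. So $\psi$ drops at $\sigma_j$ by an amount
$\varepsilon_j\geq0$, and $c_{j+1}\geq c_j$. Explicitly,
$$\varepsilon_j=\arcsin\frac{\sigma_j-c_j}{r_j}
-\arcsin\frac{\sigma_j-c_{j+1}}{r_j}
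=\int_{c_j}^{c_{j+1}}\frac{dc}{\sqrt{r_j^2-(c-\sigma_j)^2}}.$$
Now view $c$ as a value of the parameter $\sigma$. Since
$|z(c)-z(\sigma_j)|\leq|c-\sigma_j|$, inequality~(\ref{floor:eq}) shows that
$$r_j^2-(c-\sigma_j)^2\leq r_j^2-|z(c)-z(\sigma_j)|^2\leq H(z(c))^2.$$
The function $\psi$ is periodic, so over one period its increase equals the sum
of its drops. We conclude that
$$\Lambda=\sum_{j=1}^m\varepsilon_j\geq\int_{c_1}^{c_1+S}\frac{dc}{H(z(c))},$$
and the path $z|_{[c_1,c_1+S]}$ is the required one. \finedim{unfold:lem}

\paragraph{The conformal metric.} For $\kappa=0$, the obvious bound $H\leq1$
would now lead to the constant $2\pi$. To do better we use the fact that $H$ is
close to its maximum only on a family of small disjoint balls. Set
$$h_0=\tfrac12\sqrt{3+\kappa^2}=\tfrac12\cot(\alpha/2),\qquad
D_a=\{p:\ r(a)^2-|p-a|^2>h_0^2\}.$$
By~(\ref{packing:eq}), $D_a$ is either empty or an open ball centred at $a$,
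whose radius $\rho_a$ satisfies
$$\rho_a^2=\lambda_a^{-2}-\tfrac34,\qquad\rho_a\leq\tfrac12.$$

\begin{lem}\label{balls:lem}
The balls $D_a$ are pairwise disjoint.
\end{lem}

\dimo{balls:lem} Let $x=\rho_a$ and $y=\rho_{a'}$. As $x,y\leq\frac12$, we have
$\frac34-xy\geq\frac12\geq\frac12(x+y)$. Then~(\ref{packing:eq}) gives
$$|a-a'|^2\geq\big(\tfrac34+x^2\big)\big(\tfrac34+y^2\big)
=\big(\tfrac34-xy\big)^2+\tfrac34(x+y)^2\geq(x+y)^2,$$
as required. \finedim{balls:lem}

It follows that $H(p)^2=r(a)^2-|p-a|^2$ on $D_a$, while
$H\leq h_0\leq1/\alpha$ outside the balls.

\begin{lem}\label{psi:lem}
There is a $P$-equivariant map $\Psi:\mr^{n-1}\to\mr^{n-1}$ such that
$$\alpha\,|\Psi(q)-\Psi(p)|\leq\int\frac{|dz|}H$$
along every polygonal path from $p$ to $q$.
\end{lem}

\dimo{psi:lem} Let $\Psi$ be the identity outside the balls. For $p\in D_a$ and
$\rho=|p-a|$, set
$$\Psi(p)=a+\frac{f_a(\rho)}\alpha\cdot\frac{p-a}\rho,\qquad
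f_a(\rho)=\min\Big\{\alpha\rho,\ \arcsin\frac\rho{r(a)}\Big\},$$
with $\Psi(a)=a$. This definition is equivariant. To check continuity across
$\partial D_a$, recall that $r(a)^2=\rho_a^2+h_0^2$. The function
$\arctan(\rho/h_0)$ is concave on $[0,\frac12]$, and it agrees with $\alpha\rho$
at both ends of this interval. So
$$\arcsin\frac{\rho_a}{r(a)}=\arctan\frac{\rho_a}{h_0}\geq\alpha\rho_a,$$
that is, $f_a(\rho_a)=\alpha\rho_a$.

It remains to show that $\alpha\Psi$ stretches by at most $1/H$. Outside the
balls this is the inequality $\alpha\leq1/H$. In $D_a$ the tangential and radial
stretching factors are $f_a(\rho)/\rho$ and $f_a'(\rho)$. For the first one we
have
$$\frac{f_a(\rho)}\rho\leq\frac1\rho\arcsin\frac\rho{r(a)}
\leq\frac1{\sqrt{r(a)^2-\rho^2}}=\frac1H.$$
The second one equals $1/H$ where $f_a$ is given by the arcsine, and it equals
the first one where $f_a(\rho)=\alpha\rho$. \finedim{psi:lem}

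\dimo{length:prop} With $p$ as in Lemma~\ref{unfold:lem}, we have
$$\Lambda\geq\alpha\,|\Psi(\gamma p)-\Psi(p)|
=\alpha\,|\gamma\Psi(p)-\Psi(p)|,$$
and the conclusion follows. \finedim{length:prop}

\section{The filled complex}\label{complex:section}

We prove here Theorem~\ref{main:teo}. Given $\ell\geq6$, we set
$\kappa=\sqrt{\cot^2(\pi/\ell)-3}$, so that $\alpha=2\pi/\ell$. The value
$\ell=6$ corresponds to $\kappa=0$. For $v\in\VV$ we denote by $N_v$ the
appropriate conjugate of one of the $N_i$'s, and by $L_v$ the link of $v$.

\paragraph{Curvature.} We need three results from~\cite{brha}, all concerning
complexes with finitely many shapes.
\begin{itemize}
\item A complex with cells of curvature $\chi$ is locally $\CAT(\chi)$ if and
only if its vertex links are $\CAT(1)$ (Theorem II.5.2). If $\chi\leq0$ and the
complex is simply connected, it is then $\CAT(\chi)$ (Theorem II.5.4).
\item A locally $\CAT(1)$ piecewise spherical complex is $\CAT(1)$ if it has no
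isometrically embedded circle of length less than $2\pi$ (Theorem II.5.4).
\item If all the local developments of a complex of groups are non-positively
curved, then its local groups inject into its fundamental group (Theorem
III.$\mathcal C$.4.17).
\end{itemize}

\begin{lem}\label{quotient:lem}
If the filling has length at least $\ell$, then $L_v/N_v$ is $\CAT(1)$.
\end{lem}

\dimo{quotient:lem} The group $N_v$ acts freely and properly on $L_v$, so the
quotient is locally $\CAT(1)$ by Lemma~\ref{local:lem}. Consider a closed local
geodesic in it. If it lifts to a closed curve, its length is at least $2\pi$ by
the same lemma. Otherwise it lifts to a local geodesic which is periodic under a
non-trivial element of $N_v$. By Proposition~\ref{length:prop}, its length is
then at least $\alpha\ell=2\pi$. \finedim{quotient:lem}

Applying this to the trivial filling, we see that $\Sigma$ has curvature at most
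$-\kappa^2$. After an invariant barycentric subdivision, the action of $\Gamma$
defines a complex of groups over $\Sigma/\Gamma$. Its fundamental group is
$\Gamma$, and its only non-trivial local groups are the $P_i$'s. If we replace
each $P_i$ by $P_i/N_i$, we get a complex of groups with fundamental group $G$.
Its local developments at the cusps are cones over the spaces $L_v/N_v$, and the
other ones are unchanged. By Lemma~\ref{quotient:lem} they are all
non-positively curved. Therefore $P_i/N_i$ injects into $G$, that is,
$K\cap P_i=N_i$.

It follows that the vertex links of $X=\Sigma/K$ are exactly the spaces
$L_v/N_v$. Moreover $X$ is simply connected, because $\Sigma$ is simply
connected and $K$ is generated by elements with a fixed point. So $X$ is
$\CAT(-\kappa^2)$. Taking $\ell=6$ and using Lemma~\ref{shape:lem}, we get
point~\ref{flat:point} of Theorem~\ref{main:teo}. For $\ell>6$ we pass to the
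metric $\kappa^2g$ and get point~\ref{hyp:point}, except for the volume
estimate.

\paragraph{Volume.} Assume $\ell>6$. Radial projection identifies $X/G$, minus
its vertices, with $M$, so we can compare the two volume forms. For $x$ in a
facet $F$, let $T=\sqrt{-\la x,x\ra}$. In the notation of
Lemma~\ref{shape:lem} we have $T^2=b_F^2-|\eta|^2$. The metric of $M$ is the
Klein metric of radius $b_F$, whose volume density is $b_F\,T^{-(n+1)}$.
By~(\ref{klein:eq}), the new density is $R\,(T^2+\kappa^{-2})^{-(n+1)/2}$. Since
$R>b_F$, the ratio of the new density to the old one is at least
$$J=\Big(\frac{\kappa^2T^2}{1+\kappa^2T^2}\Big)^{\frac{n+1}2}.$$

Let $p=x/T\in\mh^n$. Denote by $\tau(p)$ the depth of $p$ in the horoball which
contains it, with $\tau(p)=0$ if there is none. Then
$-2\la p,w\ra\geq{\rm e}^{-\tau(p)}$ for all $w\in\VV$. As $x$ is a convex
combination of elements of $\VV$, we deduce that
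$2T=-2\la p,x\ra\geq{\rm e}^{-\tau(p)}$. Hence
$$J\geq{\rm e}^{-(n+1)\tau}
\Big(\frac{\kappa^2}{4+\kappa^2}\Big)^{\frac{n+1}2},\qquad{\rm where}\quad
\frac{\kappa^2}{4+\kappa^2}=1-4\sin^2\frac\pi\ell=2\cos\frac{2\pi}\ell-1.$$
In a cusp, the volume is distributed according to the probability measure
$(n-1){\rm e}^{-(n-1)\tau}d\tau$. So the mean of ${\rm e}^{-(n+1)\tau}$ is
$(n-1)/(2n)$ on each cusp, and it is $1$ on the rest of $M$. This completes the
proof of point~\ref{hyp:point}.

\paragraph{Sharpness.} To prove point~\ref{sharp:point}, take
$E=\mr\times\mr\times\mr^{n-1}$ with the quadratic form $|z|^2-xy$. Let
$\Gamma_0$ be the group of isometries preserving $\mz^{n+1}$ and the future
cone. It is a non-uniform lattice. Let $\Gamma$ be its principal congruence
subgroup of level $3$, which is torsion-free. We take for $\VV$ the set of
primitive integral future null vectors. For distinct $v,w\in\VV$ the number
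$-2\la v,w\ra$ is a positive integer, so~(\ref{lambda:eq}) holds.

The translations in $\Gamma_0$ which fix $v_0=(0,1,0)$ are the maps
$$(x,y,z)\mapsto(x,\ y+2t\cdot z+|t|^2x,\ z+xt),\qquad t\in\mz^{n-1},$$
and such a map moves $\partial B_{v_0}$ by $|t|$. Let $N_{v_0}$ consist of those
with $t\in6\mz^{n-1}$. It is contained in $\Gamma$ and normal in the stabilizer
of $v_0$ in $\Gamma_0$, so we can transport it to the whole orbit
$\Gamma_0v_0$. At the remaining cusps choose any normal subgroups of finite
index consisting of translations by at least $6$. We get a filling of length at
least $6$, and $G$ acts properly and cocompactly on the $\CAT(0)$ complex $X$.
We will find a flat plane in $X$, which implies that $G$ is not word hyperbolic.

Let $e_1$ be the first basis vector of $\mr^{n-1}$. The vectors
$(p^2,q^2,pq\,e_1)$, for coprime $p$ and $q$, form the orbit of $v_0$ under a
copy of ${\rm PSL}(2,\mz)$ in $\Gamma_0$. For two of them we have
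$\lambda=|pq'-p'q|$. If $v_1,v_2,v_3$ correspond to a Farey triangle, the
functional $-2\la\,\cdot\,,v_1+v_2+v_3\ra$ equals $2$ on these three vectors and
is at least $3$ on the rest of $\VV$. So the Farey triangles are faces of
$\Sigma$, and they are equilateral with side $1$. The sixth powers of the
parabolic elements of ${\rm PSL}(2,\mz)$ belong to $K$. The quotient of the
Farey complex by the group they generate is the equilateral tiling of the
Euclidean plane. We obtain a map $\mr^2\to X$ which is isometric on each
triangle.

At a vertex, the link in $\mr^2$ maps to a homotopically non-trivial loop of
length $2\pi$ in the compact space $L_v/N_v$. A shortest loop in its free
homotopy class is a closed local geodesic, so it has length at least $2\pi$.
Thus our loop is itself a local geodesic. Since $L_v/N_v$ is $\CAT(1)$, it is
isometrically embedded. So $\mr^2\to X$ is a local isometry near the vertices.
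It is then a local isometry everywhere, because the local structure of $X$ is
constant along each open cell. A local isometry between complete $\CAT(0)$
spaces is an isometric embedding~\cite[II.4.14]{brha}. The proof of
Theorem~\ref{main:teo} is complete. \finedim{main:teo}

\section{The filled manifold}\label{manifold:section}

Let $W$ be as in Theorem~\ref{filling:teo}, and let $N_i$ be generated by the
$i$-th slope. This is a filling of length at least $\ell$, and $G=\pi_1(W)$.

\paragraph{Asphericity.} Since $K\cap P_i=N_i$, the cores are $\pi_1$-injective.
So the universal cover $\widetilde W$ is obtained from a cover $Z$ of the
truncated manifold by attaching a copy of $D^2\times\mr^{n-2}$ to each boundary
component. The complex $X$ is obtained from $Z$ by attaching a cone to each
boundary component. Collapsing the lifts of the cores gives an equivariant map
$\widetilde W\to X$. It is a homotopy equivalence, because in both cases the
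attached pieces are contractible. Being $\CAT(0)$, the space $X$ is
contractible. This proves point~\ref{asph:point} of Theorem~\ref{filling:teo}.
From now on we assume $\ell>6$ and use the $\CAT(-1)$ metric on $X$.

\paragraph{Relative hyperbolicity.} The $1$-skeleton of $X$ is quasi-isometric
to $X$, so it is a hyperbolic graph. The group $G$ acts on it with finitely many
orbits of edges, with trivial edge stabilizers, and with the conjugates of the
$P_i/N_i$'s as vertex stabilizers. By Bowditch's definition~\cite{bowd},
point~\ref{rel:point} follows if every edge lies in finitely many circuits of
each length $m$.

Fix $\varepsilon>0$ such that the $\varepsilon$-ball about each vertex is a cone
over its link. Let $e,e'$ be consecutive edges of a circuit of length $m$,
meeting at a vertex $x$. The part of the circuit outside the $\varepsilon$-ball
about $x$ joins $e$ to $e'$, and projection onto this ball does not increase
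length. So $e$ and $e'$ are joined in the link of $x$ by a path whose length is
bounded in terms of $m$. Bounded subsets of the link contain finitely many
vertices. Hence $e$ leaves finitely many choices for $e'$, and we conclude by
going round the circuit.

\paragraph{Simplicial volume.} We use Gromov's straightening
argument~\cite{grom}, which was adapted to singular spaces by
Yamaguchi~\cite{yama}. As $X$ is not locally compact, we include the estimate we
need. Let $f$ be a Lipschitz map from a domain of $\mr^j$ to $X$. By metric
differentiability~\cite{kirc}, and because $X$ is a countable union of
Riemannian cells, at almost every $x$ there is a quadratic form $q_f$ with
$$d(f(x+\xi),f(x))=\sqrt{q_f(\xi)}+o(|\xi|).$$
We set $\mass(f)=\int\sqrt{\det q_f}$. A {\em straight} simplex with given
ordered vertices is defined inductively, as the geodesic cone from the last
vertex over the straight simplex spanned by the others. It is a Lipschitz map.

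\begin{lem}\label{mass:lem}
For $j\geq2$, a straight $j$-simplex in $X$ has mass at most $\pi/(j-1)!$.
\end{lem}

\dimo{mass:lem} Let $f$ be as above and $o\in X$. Put $r(x)=d(o,f(x))$, and let
$\hat f(t,x)$ be the point of $[o,f(x)]$ at distance $t\,r(x)$ from $o$. The
$\CAT(-1)$ inequality gives, almost everywhere on $\{r>0\}$,
$$q_{\hat f}\leq\big(d(tr)\big)^2+
\Big(\frac{\sinh tr}{\sinh r}\Big)^2(q_f-dr^2).$$
Since $\int_0^r(\sinh s/\sinh r)^j\,ds\leq1/j$, we get
\begin{equation}\label{cone:eq}
\mass(\hat f)\leq\frac1j\int\sqrt{\det(q_f-dr^2)}\leq\frac1j\,\mass(f).
\end{equation}
So it is enough to treat triangles. Let $f$ be a unit speed geodesic. If it
passes through $o$, then $|r'|=1$ almost everywhere and the mass of $\hat f$ is
zero. Otherwise, comparison with $\mh^2$ gives $r''\geq(1-r'^2)\coth r$ in the
sense of distributions. Then $\arcsin r'$ is non-decreasing, with derivative at
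least $\sqrt{1-r'^2}$ almost everywhere. The first inequality
in~(\ref{cone:eq}) yields $\mass(\hat f)\leq\int\sqrt{1-r'^2}\leq\pi$.
\finedim{mass:lem}

Let $\sum a_i\sigma_i$ be a real fundamental cycle of $W$. Lift each $\sigma_i$
to $\widetilde W$, map it to $X$, replace it by the straight simplex with the
same vertices, and project to $X/G$. Geodesics in $X$ are unique, so
straightening is $G$-equivariant and equivariantly chain homotopic to the
identity. The map $W\to X/G$ is a homeomorphism away from the cores. Therefore
the resulting Lipschitz cycle represents the fundamental class of the oriented
pseudomanifold $X/G$, and it covers almost every point with total multiplicity
$1$. By the area formula and Lemma~\ref{mass:lem},
$$\vol(X/G)\leq\frac\pi{(n-1)!}\sum|a_i|.$$
Together with Theorem~\ref{main:teo}(\ref{hyp:point}), this proves
point~\ref{norm:point}. \finedim{filling:teo}

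\paragraph{Dimension three.} It remains to prove Corollary~\ref{three:cor}. The
passage from the volume estimate to finiteness is the argument of Cooper and
Lackenby~\cite{cola}.

\vspace{5pt}
\dimo{three:cor} Since $W$ is hyperbolic, $\vol(W)=v_3\|W\|$, where
$v_3=1.0149\dots$ is the volume of the regular ideal tetrahedron. The first
point follows from Theorem~\ref{filling:teo}, because $2v_3/(3\pi)>1/5$.

Suppose that $W$ arises from infinitely many distinct pairs, each consisting of
a manifold $M_j$ and a set of slopes of length at least $\ell$. By the first
point the volumes of the $M_j$'s are bounded. By the theory of J{\o}rgensen and
Thurston~\cite{thurston}, we can assume that $M_j$ converges geometrically to a
manifold $M_\infty$, and that $M_j$ is obtained from $M_\infty$ by filling a
fixed, possibly empty, set of cusps along slopes tending to infinity. So for
each $j$ the manifold $W$ is a filling of all the cusps of $M_\infty$. After
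passing to a subsequence, on each cusp the slope is either constant or tends to
infinity. The second case occurs at least once, because the pairs are distinct.

The constant slopes lie on cusps which survive in $M_j$. Shrink the
neighbourhoods of these cusps until the slopes have length exactly $\ell$. In
the limit we get cusp neighbourhoods in $M_\infty$, with disjoint interiors, on
which the slopes still have length $\ell>6$. By the $6$-theorem, filling along
the constant slopes gives a cusped hyperbolic manifold $M'$. Then $W$ is
obtained from $M'$ by filling along slopes which tend to infinity with $j$. The
volumes of such fillings are smaller than $\vol(M')$ and converge to
it~\cite{thurston}, so they cannot all equal $\vol(W)$. \finedim{three:cor}

\end{document}
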